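\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Div}{{\rm div}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hM}{\widehat M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Compactness of metrics with scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for lower scalar curvature bounds in every dimension. Let $g_j$ be metrics on a closed manifold $M^n$ with $R_{g_j}\ge\kappa$, and suppose that $g_j$ and $g_j^{-1}$ are bounded in $L^p$ for an explicit $p=p(n)$. Then a subsequence converges strongly, up to reparametrization by Sobolev maps, to a measurable Riemannian metric $g$. The volume measures converge, and $R_g\ge\kappa$ wherever $g$ is smooth. There is no smallness, symmetry, spin or Ricci curvature assumption. For uniformly Euclidean metrics, the Sobolev energies, the spectrum and the $d_q$-distances converge to those of $g$. We also prove that the torus rigidity theorem is stable in this class. The main tool is a Rellich theorem for one-forms in which scalar curvature takes the place of Ricci curvature.
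\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The positive mass theorem \cite{SY,Wi81} and the rigidity of flat tori \cite{SYtorus,GL80} are the basic theorems on nonnegative scalar curvature. They remain true for many singular metrics. We refer to Miao \cite{Miao}, Lee--LeFloch \cite{LL}, Li--Mantoulidis \cite{LiMa}, Jiang--Sheng--Zhang \cite{JSZ}, and the recent papers \cite{KWW,LLS}. In these works the singular metric is given in advance. One reason to study such metrics is the expectation of Gromov \cite{Gr} and Sormani \cite{So} that they belong to a compactness theory, as Ricci limit spaces do \cite{CC}. This raises the following question.

{\it Does a sequence of metrics with scalar curvature bounded below have a convergent subsequence, and is the limit Riemannian?}

The convergence cannot be a convergence of distances. Lee--Naber--Neumayer \cite{LNN} and Kazaras--Xu \cite{KX} showed that shortcuts can be inserted at almost no cost in volume or scalar curvature.

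The positive results known to us are of three kinds. In the first, convergence is a hypothesis. Gromov \cite{Gr} and Bamler \cite{Ba} proved that lower bounds pass to smooth $C^0$ limits, Burkhardt-Guim \cite{BG} treated continuous limits, and Mazurowski--Yao \cite{MY} studied convergence in measure. In the second, the sequence has a special form: it is rotationally symmetric \cite{PTW}, a warped product \cite{TW}, or conformal to controlled metrics \cite{CL}. In the third, the sequence is close to a rigid model. This includes the stability of the positive mass theorem, due to Dong--Song \cite{DS} and Wang--Zhang \cite{WZ}. It also includes the compactness theorem of \cite{LNN}, which is the closest to ours. There Perelman's entropy is assumed to be almost Euclidean, and this makes the metric $L^p$-close to the Euclidean one in suitable charts.

Our main theorem replaces closeness in $L^p$ by boundedness in $L^p$, with an arbitrary bound. Throughout, $(M^n,h)$ is a fixed closed connected smooth Riemannian manifold with $n\ge3$.

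\begin{theorem}\label{t:main}
Let $6(n+2)^2\le p\le\infty$. Let $g_j$ be smooth metrics on $M$, and suppose that there are measurable functions $\Lambda_j\ge1$ with
\begin{equation}\label{e:hyp}
\Lambda_j^{-2}h\le g_j\le\Lambda_j^2h,\qquad R_{g_j}\ge-\Lambda_j^2,\qquad \sup_j\|\Lambda_j\|_{L^p(h)}<\infty .
\end{equation}
After passing to a subsequence, there are a measurable Riemannian metric $g$ on $M$ and smooth maps $\Phi_j:M\to M$ such that:
\begin{enumerate}
\item $\Phi_j\to\id$ uniformly, and $|d\Phi_j|_h$ is bounded in $L^{p/(n+2)}(h)$;
\item $|\Phi_j^*g-g_j|_{g_j}\to0$ in measure;
\item the volume measures $\mu_{g_j}$ converge weakly to $\mu_g$;
\item if $R_{g_j}\ge\kappa$ for a constant $\kappa$ and all $j$, then $R_g\ge\kappa$ on every open set where $g$ is smooth.
\end{enumerate}
\end{theorem}

The statement is strongest for uniformly Euclidean metrics. For $1<q<\infty$ put
\[
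\cE^q_g(u)=\int_M|du|_g^q\,d\mu_g,\qquad d_{q,g}(x,y)=\sup\{|u(x)-u(y)|:\cE^q_g(u)\le1\}.
\]
For $q>n$ the second expression is the distance introduced in \cite{LNN}.

\begin{theorem}\label{t:unif}
Suppose that $\Lambda^{-2}h\le g_j\le\Lambda^2h$ and $R_{g_j}\ge\kappa$, with constants $\Lambda$ and $\kappa$. Then in Theorem \ref{t:main} we have $\Lambda^{-2}h\le g\le\Lambda^2h$, the maps $\Phi_j$ are uniformly Lipschitz, and $\Phi_j^*g-g_j\to0$ in $L^q$ for every $q<\infty$. Moreover:
\begin{enumerate}
\item $\cE^q_{g_j}$ $\Gamma$-converges to $\cE^q_g$ in $L^1(M)$ for every $1<q<\infty$;
\item every eigenvalue of the Laplacian of $g_j$ converges to the corresponding eigenvalue of $g$;
\item $d_{q,g_j}\to d_{q,g}$ uniformly for every $q>n$.
\end{enumerate}
\end{theorem}

Convergence of the Dirichlet energies alone is the $H$-convergence of homogenization theory \cite{MT,DM}. It is a weak convergence, and it holds along a subsequence for any uniformly Euclidean metrics. The next corollary is an analogue of Colding's volume convergence theorem \cite{Co}. It also extends the theorem of Gromov and Bamler to this weak topology.

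\begin{corollary}\label{c:H}
Let $g_j$ be as in Theorem \ref{t:unif}. If $\cE^2_{g_j}$ $\Gamma$-converges to $\cE^2_{\bar g}$ for a smooth metric $\bar g$, then $\Vol(M,g_j)\to\Vol(M,\bar g)$ and $R_{\bar g}\ge\kappa$.
\end{corollary}

Gromov \cite{Gr} conjectured that suitably normalized tori with almost nonnegative scalar curvature converge to flat tori in a weak topology of Sobolev type. Results of this kind are known under an entropy bound close to the Euclidean value \cite{LNN}, in conformal classes \cite{CL}, and under a lower Ricci bound \cite{BX}. We prove it under \eqref{e:hyp}.

\begin{theorem}\label{t:torus}
Let $g_j$ be metrics on $T^n=\RR^n/\mathbb Z^n$ which satisfy \eqref{e:hyp} with $p\ge6(n+2)^2$. Suppose that the negative part of $R_{g_j}$ tends to $0$ in measure. After passing to a subsequence, there are a flat metric $g_0$ and smooth maps $\Phi_j:T^n\to T^n$, homotopic to the identity and bounded in $W^{1,p}$, such that $\Phi_j^*g_0-g_j\to0$ in $L^q$ for all $q<p/2$. Moreover, $\Vol(T^n,g_j)\to\Vol(T^n,g_0)$.
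\end{theorem}

\begin{remark}
The curvature bound is essential. Let $a>0$ be a nonconstant smooth periodic function, and put $g_j=a(jx^1)^{2/(n-2)}\delta$ on $T^n$. The Dirichlet energies converge to that of a flat metric of volume at most $(\int a)^{n/(n-2)}$. The volume of every $g_j$ is the larger number $\int a^{n/(n-2)}$. The maps $\Phi_j$ are also needed, since one can pull back a fixed metric by rapidly oscillating bi-Lipschitz diffeomorphisms.
\end{remark}

\begin{remark}
We have not optimized $p$, and we do not claim that $\Phi_j$ is a diffeomorphism. Some control of the metrics is necessary: a connected sum of $j$ round spheres of volume $1/j$ has positive scalar curvature and no $n$-dimensional limit. We do not treat the conjectures in \cite{So}, where \eqref{e:hyp} is replaced by bounds on volume, diameter and minimal surfaces.
\end{remark}

\begin{remark}
The main step is Proposition \ref{p:rellich}: if one-forms $\alpha_j$ have bounded curl and divergence, then $|\alpha_j|$ is precompact in measure. With a lower Ricci bound, such statements come from the Bochner formula \cite{Ho}. We apply the Lichnerowicz formula to $\alpha_j\cdot\psi_j$ instead, where $\psi_j$ is a spinor of bounded energy. Multiplying a form by a spinor is a classical device. The difficulty is that there is no pointwise bound for $\alpha_j$, so $D(\alpha_j\cdot\psi_j)$ is bounded only in $L^1$. We overcome it with an $L^1$ resolvent estimate. The spinors come from a localized index argument, which follows ideas of Gromov--Lawson \cite{GL83}, Vafa--Witten \cite{VW}, Witten \cite{Wi82} and Cecchini \cite{Ce}.
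\end{remark}

\vskip 3mm
\noindent
\textbf{Organization:}
Section 2 contains the Sobolev inequalities and the index argument. In Section 3 we prove the Rellich theorem and construct the limit metric. In Section 4 we study the energies and the scalar curvature of the limit, and then treat the torus. The appendices contain a truncation lemma and the resolvent estimate.

\section{Background}

We assume \eqref{e:hyp} from now on, and put $p_0=6(n+2)^2$. The symbols $|A|$, $\|\cdot\|_s$, $\fint$ and the words ``in measure'' refer to $h$. The symbols $R_j$, $\mu_j$, $|\cdot|_j$, $\|\cdot\|_{s,j}$ refer to $g_j$. Constants do not depend on $j$, and we pass to subsequences without changing notation. A sequence $f_j$ is \emph{bounded in measure} if $\sup_j|\{|f_j|>t\}|\to0$ as $t\to\infty$.

\begin{definition}[weight]
A sequence of functions has \emph{weight} $a$ if it is bounded in $L^{p/a}(h)$.
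\end{definition}

Weights add under multiplication. The sequence $\Lambda_j$ has weight $1$. The densities $v_j=d\mu_j/d\mu_h$ and their inverses have weight $n$. In particular, a set has small $\mu_j$-measure if and only if it has small $\mu_h$-measure, uniformly in $j$.

We may assume that $v_j\rightharpoonup v$ and that $1/v_j$ converges weakly in $L^2$. By convexity, $1/v$ is at most the weak limit of $1/v_j$. So $v>0$ almost everywhere and $1/v\in L^{p/n}$. Egorov's theorem gives the following rule, for $1<s<\infty$:
\begin{equation}\label{e:egorov}
f_j\to f\text{ in measure and }\sup_j\|f_jv_j\|_s<\infty\quad\Longrightarrow\quad f_jv_j\rightharpoonup fv\text{ in }L^s .
\end{equation}

\begin{definition}[the manifold $\hM$]
Replace $M$ by its orientation cover if it is not orientable, and then take the product with a circle if $n$ is odd. The result $\hM$ is connected and oriented, and has even dimension $m\le n+1$. We lift all metrics and functions to $\hM$, adding $dt^2$ to the metrics when $n$ is odd, and keep their names.
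\end{definition}

Condition \eqref{e:hyp} holds on $\hM$, and $v_j^{\pm1}$ still has weight $n$.

\subsection{Sobolev inequalities}
Put
\[
s_0=\frac{4m}{2m+1},\qquad s_1=\frac{4m}{2m-1},\qquad s_2=\frac{4m}{2m-3}.
\]

\begin{lemma}\label{l:sob}
Let $W_j\ge0$ have weight $2n+6$, and let $\epsilon>0$. The following hold for Lipschitz functions on $M$ and on $\hM$.
\begin{enumerate}
\item $\|dw\|_{s_0}\le C\|dw\|_{2,j}$, $\ \|w\|_1\le C\|w\|_{2,j}$, and $\|w\|_{s_2}\le C(\|dw\|_{2,j}+\|w\|_1)$.
\item $\int W_jw^2d\mu_j\le\|W_jv_j\|_{2m}\|w\|_{s_1}^2\le\epsilon\|dw\|_{2,j}^2+C_\epsilon\|w\|_1^2$.
\item If $\|dw_j\|_{2,j}+\|w_j\|_1\le C$, then $w_j$ is precompact in $L^{s_1}(h)$.
\item If $B\subset\hM$ is an $h$-ball of small radius $r$, then
\[
\fint_Bw^2+r^{-m}\int_B\Lambda_j^2w^2d\mu_j\le\epsilon r^{2-m}\int_B|dw|_j^2d\mu_j+C'\Big(\fint_B|w|\Big)^2,
\]
where $C'$ depends only on $h$, $\epsilon$ and an upper bound for $\fint_B\Lambda_j^{p_0}$.
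\end{enumerate}
\end{lemma}

\begin{proof}
We have $|dw|_h\le(|dw|_jv_j^{1/2})(\Lambda_jv_j^{-1/2})$. The second factor has weight $(n+2)/2$, so it is bounded in $L^{4m}$. Since $1/s_0=1/2+1/(4m)$, H\"older's inequality gives the first estimate in (1). The second follows from $\int v_j^{-1}\le C$. The third is the Sobolev inequality of $h$, because $1/s_2=1/s_0-1/m$.

The sequence $W_jv_j$ has weight $3n+6$, so it is bounded in $L^{2m}$. Thus (2) follows from H\"older's inequality and interpolation, as $s_1<s_2$. Part (3) is Rellich's theorem for $h$. For (4), multiply both metrics by $r^{-2}$, which changes neither $\Lambda_j$ nor $v_j$, and repeat the proof on the unit ball.
\end{proof}

\subsection{Dirac operators}
We use Dirac bundles in the sense of \cite[II.5]{LM}.

\begin{definition}
A sequence of Dirac bundles over $(\hM,g_j)$ is \emph{admissible} if its Dirac operators satisfy
\[
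D^2=\nabla^*\nabla+\tfrac14R_j+\cF_j,\qquad|\cF_j|\le C\Lambda_j^2 .
\]
\end{definition}

For such a sequence, Kato's inequality $|d|\phi||_j\le|\nabla\phi|$ and Lemma \ref{l:sob} give
\begin{equation}\label{e:garding}
\|\nabla\phi\|_{2,j}^2\le2\|D\phi\|_{2,j}^2+C\|\phi\|_{2,j}^2 .
\end{equation}

No spin assumption is needed to produce these bundles. Embed $\hM$ in a Euclidean space of even dimension, and fix a metric connection on its normal bundle $\nu$. The bundle $T\hM\oplus\nu$ is trivial, hence spin. Let $S_j$ be its complex spinor bundle, for the metric $g_j$ on the first summand. Locally $S_j$ is the spinor bundle of $g_j$ twisted by that of $\nu$. So $S_j$ is admissible, and its curvature term $\cF_j^\nu$ vanishes wherever $\nu$ is flat. Let $\Gamma=i^{m/2}e_1\cdots e_m$ be the chirality operator of $(T\hM,g_j)$.

In the next lemma $y$ is a chart of $\hM$ whose image contains the closed ball of radius $r$. We write $\|A\|_{\tr}$ for the sum of the singular values of a linear map $A$.

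\begin{lemma}\label{l:index}
There is a function $\theta$ on $\hM$ with $\theta=|y|$ on $\{|y|\le r/2\}$, $\theta\ge r/2$ elsewhere, and $\theta=r$ outside $\{|y|<r\}$, which has the following property. Let $\Phi:\hM\to\hM$ be smooth and homotopic to the identity, let $\lambda>0$, and put $f=y\circ\Phi$. Then $S_j$, twisted by a Hermitian bundle with connection that is independent of $j$, has a smooth section $\Psi\ne0$ with
\begin{equation}\label{e:index}
\int_{\hM}|\nabla\Psi|^2+\Big(\frac{R_j}4+\lambda^2(\theta\circ\Phi)^2-\lambda T-F-|\cF_j^\nu|\Big)|\Psi|^2\,d\mu_j\le0 .
\end{equation}
Here $T=\|df\|_{\tr}$ and $F=0$ on $\{|f|\le r/2\}$. On $\{|f|<r\}$ we have $T\le C(m)|df|_j$ and $F\le C(m)r^{-2}|df|_j^2$. Both vanish outside $\{|f|<r\}$.
\end{lemma}

\begin{proof}
Let $\Delta^+\oplus\Delta^-$ be the spinor module of $\RR^m$, with odd self-adjoint endomorphisms $\hat c(y)$ such that $\hat c(y)^2=|y|^2$. Choose $\theta$ radial, smooth away from $y=0$, and equal to $r$ for $|y|\ge3r/4$. On the ball $\{|y|<r\}$ let $E^\pm$ be the trivial bundle with fibre $\Delta^\pm$, and put $\Theta=\theta\,\hat c(y/|y|)$. Give $E^+$ the trivial connection. Give $E^-$ a unitary connection which is trivial for $|y|\le r/2$ and makes $\Theta$ parallel for $|y|\ge3r/4$. We obtain these data by scaling from $r=1$.

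For $|y|\ge3r/4$ the pair $(E,\Theta)$ is isomorphic to a constant one, so it extends to $\hM$, with $\Theta^2=\theta^2$. The difference $E^+-E^-$ is the Bott class, and its Chern character is a generator of $H^m(\hM;\mathbb Z)$.

Pull $(E,\Theta)$ back by $\Phi$, and consider $P=D+\lambda\,\Gamma\otimes\Theta$ on $S_j\otimes\Phi^*E$. This operator is self-adjoint and odd for the product grading. The term of order zero does not change its index. By the Atiyah--Singer theorem \cite[Theorem 4.3]{BGV} the index is $\pm2^{({\rm rank}\,\nu)/2}$. So $P\Psi=0$ for some $\Psi\ne0$. Since $\Gamma$ anticommutes with Clifford multiplication,
\[
P^2=D^2+\lambda\sum_ie_i\Gamma\otimes\nabla_{e_i}\Theta+\lambda^2\Theta^2 .
\]
On $\{|f|\le r/2\}$ we have $\nabla_{e_i}\Theta=\hat c(df(e_i))$. Taking the $e_i$ to be singular vectors of $df$, we see that the sum has norm at most $\|df\|_{\tr}$ there. Now integrate $\langle P^2\Psi,\Psi\rangle=0$ and use the Lichnerowicz formula. The function $F$ bounds the contribution of the curvature of $\Phi^*E$.
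\end{proof}

\section{Compactness theorem: Convergence}

In this section we prove parts (1)--(3) of Theorem \ref{t:main}. We first find spinors of bounded energy whose limits have no common zero set of positive measure. We use them to prove the Rellich theorem. We then apply that theorem to regularized coordinate functions, which produces $g$ and $\Phi_j$.

\subsection{Spinors of bounded energy}

\begin{definition}
Fix an admissible sequence of Dirac bundles. A sequence of Lipschitz sections $\psi_j$ is \emph{tame} if $\sup|\psi_j|+\|\nabla\psi_j\|_{2,j}\le C$. A sequence $\phi_j$ is \emph{almost tame} if for every $\epsilon>0$ there is a tame sequence $\psi_j$ with $|\{|\phi_j-\psi_j|>\epsilon\}|<\epsilon$ for all $j$.
\end{definition}

\begin{lemma}\label{l:exist}
After passing to a subsequence, there are countably many admissible sequences of Dirac bundles, with tame sections $\psi_j^i$, such that $|\psi_j^i|$ converges in measure to a function $w^i$ for each $i$, and $\bigcup_i\{w^i>0\}$ has full measure in $\hM$.
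\end{lemma}

\begin{proof}
We may assume that $\Lambda_j^{p_0}\mu_h$ converges weakly to a finite measure $\sigma$. Let $B$ be an $h$-ball of small radius $r$. Apply Lemma \ref{l:index} with normal coordinates of $h$ at its center, $\Phi=\id$ and $\lambda=r^{-2}$. For fixed $B$ the resulting bundles are admissible. Writing $\Psi_j$ for the section and $w_j=|\Psi_j|$, we get
\[
\|\nabla\Psi_j\|_{2,j}^2+r^{-2}\int_{\hM\setminus B}w_j^2d\mu_j\le Cr^{-2}\int_B\Lambda_j^2w_j^2d\mu_j+C\int_{\hM}\Lambda_j^2w_j^2d\mu_j ,
\]
with $C$ independent of $B$. By Lemma \ref{l:sob}, the last term is at most $\frac12\|\nabla\Psi_j\|_{2,j}^2+C_0\|w_j\|_{2,j}^2$. If $C_0r^2\le\frac12$, it follows that
\begin{equation}\label{e:ball}
\|\nabla\Psi_j\|_{2,j}^2+r^{-2}\int_{\hM\setminus B}w_j^2d\mu_j\le C_1r^{-2}\int_B\Lambda_j^2w_j^2d\mu_j .
\end{equation}
So $w_j$ does not vanish identically on $B$, and we normalize it by $\fint_Bw_j=1$. Lemma \ref{l:sob}(4), with $\epsilon=1/(2C_1)$, and \eqref{e:ball} give
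\[
r^{2-m}\|\nabla\Psi_j\|_{2,j}^2+\fint_Bw_j^2+r^{-m}\int_{\hM}w_j^2d\mu_j\le C_2
\]
for large $j$. The constant $C_2$ depends on $B$ only through an upper bound for $\sigma(\overline B)/|B|$.

By Lemma \ref{l:sob}(3), a subsequence of $w_j$ converges in $L^2(h)$ to some $w^B$. We have $\fint_Bw^B=1$ and $\fint_B(w^B)^2\le C_2$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:fraction}
|B\cap\{w^B>0\}|\ge|B|/C_2 .
\end{equation}
The sections $\psi_j^B=\Psi_j/\sqrt{1+|\Psi_j|^2}$ are tame, and the limit of their norms is positive exactly where $w^B$ is.

Do this for all small balls with rational radius and center in a countable dense set, and take a diagonal subsequence. Suppose that the set $Z$ where every $w^B$ vanishes has positive measure. Then $Z$ has a density point $x$ at which $\sup_r\sigma(\overline{B_r(x)})/|B_r(x)|$ is finite. For balls $B$ of our family which contain $x$ and shrink to it, $C_2$ stays bounded and $|B\setminus Z|/|B|\to0$. This contradicts \eqref{e:fraction}.
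\end{proof}

\subsection{A Rellich theorem for one-forms}
Call a sequence of smooth one-forms $\alpha_j$ \emph{controlled} if
\[
\|\alpha_j\|_{2,j}+\|d\alpha_j\|_{1,j}+\|d^*\alpha_j\|_{1,j}\le C,
\]
where $d^*$ is taken with respect to $g_j$.

\begin{lemma}\label{l:module}
Fix an admissible sequence of Dirac bundles.
\begin{enumerate}
\item If $\phi_j$ and $\phi_j'$ are almost tame, then $\langle\phi_j,\phi_j'\rangle$ is precompact in measure.
\item If $\phi_j$ is almost tame and $\alpha_j$ is controlled, then $\alpha_j\cdot\phi_j$ is almost tame.
\end{enumerate}
\end{lemma}

\begin{proof}
For tame sequences, the functions $\langle\phi_j,\phi_j'\rangle$ are bounded and have bounded energy, so Lemma \ref{l:sob}(3) applies. Almost tame sequences are bounded in measure. Their inner products are therefore approximated in measure, uniformly in $j$, by those of tame sequences. This proves (1).

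Since $|\alpha_j|_j$ is bounded in measure, it suffices to prove (2) for a tame sequence $\psi_j$. Put $\phi_j=\alpha_j\cdot\psi_j$. The Clifford relations give
\begin{equation}\label{e:clifford}
D\phi_j=(d\alpha_j+d^*\alpha_j)\cdot\psi_j-\alpha_j\cdot D\psi_j-2\nabla_{\alpha_j^\sharp}\psi_j .
\end{equation}
Hence $\|\phi_j\|_{2,j}+\|D\phi_j\|_{1,j}\le C$. For $t>0$ let $\phi_j^t=(1+itD)^{-1}\phi_j$. The spectral theorem gives
\begin{equation}\label{e:spectral}
\|\phi_j^t\|_{2,j}\le\|\phi_j\|_{2,j},\qquad\|D\phi_j^t\|_{2,j}\le t^{-1}\|\phi_j\|_{2,j},
\end{equation}
and Lemma \ref{l:resolvent} gives
\begin{equation}\label{e:L1}
\|\phi_j-\phi_j^t\|_{1,j}\le C\big(t^{1/(4m)}+t\big)\|D\phi_j\|_{1,j}.
\end{equation}
For fixed $t$ and $L$, the truncation $\phi_j^t\min(1,L/|\phi_j^t|)$ is tame, by \eqref{e:spectral} and \eqref{e:garding}. If $t$ is small and $L$ is large, it is close to $\phi_j$ in measure, uniformly in $j$.
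\end{proof}

\begin{proposition}\label{p:rellich}
Let $\alpha_j^1,\dots,\alpha_j^n$ be controlled sequences of one-forms on $M$. After passing to a subsequence, the functions
\[
\langle\alpha_j^a,\alpha_j^b\rangle_j\qquad\text{and}\qquad *_j(\alpha_j^1\wedge\dots\wedge\alpha_j^n)
\]
converge in measure to finite limits. Here the Hodge star is taken with respect to local orientations.
\end{proposition}

\begin{proof}
Lift the forms to $\hM$, and put $\alpha_j^m=dt$ if $n$ is odd. It suffices to prove the statement there. Let $\psi_j$ be one of the tame sequences of Lemma \ref{l:exist}, with $|\psi_j|\to w$. The section $\psi_j'=e_1\cdots e_m\cdot\psi_j$ is tame too, because the volume element is parallel. We have
\begin{equation}\label{e:gram}
\begin{split}
\langle\alpha_j^a,\alpha_j^b\rangle_j\,|\psi_j|^2&={\rm Re}\,\langle\alpha_j^a\cdot\psi_j,\alpha_j^b\cdot\psi_j\rangle,\\
*_j(\alpha_j^1\wedge\dots\wedge\alpha_j^m)\,|\psi_j|^2&=\frac1{m!}\sum_\pi{\rm sgn}(\pi)\,\langle\alpha_j^{\pi(1)}\cdots\alpha_j^{\pi(m)}\cdot\psi_j,\psi_j'\rangle .
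\end{split}
\end{equation}
By Lemma \ref{l:module}, the right sides converge in measure along a subsequence. So the functions in the statement converge in measure on $\{w>0\}$. A diagonal argument and Lemma \ref{l:exist} finish the proof.
\end{proof}

\subsection{Construction of the limit metric}

\begin{proof}[Proof of Theorem \ref{t:main}, parts (1)--(3)]
Embed $(M,h)$ isometrically in $\RR^N$, and let $x:M\to\RR^N$ be the inclusion. For a map $U:M\to\RR^N$, its \emph{Gram matrix} is $(\langle dU^a,dU^b\rangle_j)$. Its \emph{Jacobians} are the functions $*_j(dU^{a_1}\wedge\dots\wedge dU^{a_n})$. We regard tensors on $M$ as $N\times N$ matrices which vanish in the normal directions.

\medskip\noindent\emph{Step 1. Regularized coordinates.}
For $k\in\mathbb N$ let $U_j^k$ minimize
\[
Q_j^k(U)=\int_M|dU|_j^2+k|U-x|^2\,d\mu_j ,
\]
and let $I_j(k)$ be the minimum. Then $U_j^k$ is smooth and $\Delta_jU_j^k=k(U_j^k-x)$. Also $I_j(k)\le\int|dx|_j^2d\mu_j\le C$. So for fixed $k$ the differentials of the components of $U_j^k$ are controlled. By Proposition \ref{p:rellich}, we may assume that for every $k$ the Gram matrices and Jacobians of $U_j^k$ converge in measure. We may also assume that $I_j(k)\to I(k)$. The numbers $I(k)$ increase to a finite limit $I(\infty)$.

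Since $Q_j^k$ is quadratic, for $l>k$ we have
\[
\|dU_j^l-dU_j^k\|_{2,j}^2\le Q_j^k(U_j^l)-Q_j^k(U_j^k)\le I_j(l)-I_j(k).
\]
Choose $k_j\to\infty$ so slowly that $I_j(k_j)\to I(\infty)$, and put $U_j=U_j^{k_j}$. Then $\limsup_j\|dU_j-dU_j^k\|_{2,j}^2\le I(\infty)-I(k)$, which tends to $0$ as $k\to\infty$. Hence the Gram matrices and Jacobians of $U_j$ are Cauchy in measure. Let $G$ be the limit of the Gram matrices. We have $\|U_j-x\|_{2,j}^2\le C/k_j$, so Lemma \ref{l:sob} shows that $U_j\to x$ in $L^{s_1}(h)$.

\medskip\noindent\emph{Step 2. An upper bound for $G$.}
Fix $\xi\in\RR^N$, and put $u_j=\xi\cdot U_j$ and $\ell=\xi\cdot x$. Let $\chi\ge0$ be smooth. Test the equation for $u_j$ with $\chi(u_j-\ell)$. Using Lemma \ref{l:sob}(2), we find
\[
\int\chi\langle du_j,du_j-d\ell\rangle_j\,d\mu_j\le C\|du_j\|_{2,j}\|\Lambda_j(u_j-\ell)\|_{2,j}\to0 .
\]
Therefore
\[
\int\chi|du_j|_j^2d\mu_j\le\int\chi|d\ell|_j^2d\mu_j+o(1)\le\int\chi|d\ell|_h^2\Lambda_j^2v_j\,d\mu_h+o(1).
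\]
Write the weak limit of $\Lambda_j^2v_j$ as $\Lambda_\infty^2v$. It lies in $L^{p/(n+2)}$, so $\Lambda_\infty\in L^{p/(n+1)}$. Apply \eqref{e:egorov} to $\min(|du_j|_j^2,L)$ and let $L\to\infty$. This gives
\begin{equation}\label{e:Gupper}
G(\xi,\xi)\le\Lambda_\infty^2|d\ell|_h^2\quad\text{almost everywhere}.
\end{equation}
In particular, $G$ vanishes in the normal directions, and $\tr\,G\le n\Lambda_\infty^2$.

\medskip\noindent\emph{Step 3. The maps $\Phi_j$.}
The functions $b_j=\Lambda_j(\sqrt n\Lambda_\infty+1)$ have weight $n+2$. Since $|dU_j|_h\le\Lambda_j|dU_j|_j$ and $|dU_j|_j^2\to\tr\,G$ in measure, we have $|\{|dU_j|_h>b_j\}|\to0$. The maps $U_j$ are bounded in $W^{1,s_0}(h)$. So Lemma \ref{l:trunc} gives smooth maps $V_j$, bounded in $W^{1,p/(n+2)}(h)$, with $|V_j-U_j|+|dV_j-dU_j|_j\to0$ in measure. As $p/(n+2)>n$, we have $V_j\to x$ uniformly.

Let $\Phi_j$ be the composition of $V_j$ with the nearest point projection onto $M$. Then (1) holds, and $\Phi_j$ is homotopic to the identity. The differential of the projection at $V_j$ converges uniformly to the tangential projection. Hence the Gram matrix $G_j$ of $\Phi_j$ converges in measure to $G$. For the same reason, the signed Jacobian determinant $J_j$ of $\Phi_j:(M,g_j)\to(M,h)$ converges in measure to a function $J$. We have $J^2=\det(G|_{TM})$.

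\medskip\noindent\emph{Step 4. The volume.}
The degree formula, applied on the orientation cover if necessary, gives
\begin{equation}\label{e:degree}
\int_M(f\circ\Phi_j)\,J_jv_j\,d\mu_h=\int_Mf\,d\mu_h
\end{equation}
for bounded Borel functions $f$. The function $J_jv_j$ is the Jacobian determinant with respect to $h$. It has weight $n(n+2)$, so it is bounded in $L^2$. Taking $f$ continuous in \eqref{e:degree}, we see that $J_jv_j\rightharpoonup1$. By \eqref{e:egorov}, $Jv=1$. Thus $\det(G|_{TM})=v^{-2}>0$ almost everywhere.

We define $g$ by $g^{-1}=G|_{TM}$, and put $g=h$ on the exceptional null set. Then $d\mu_g=v\,d\mu_h$, which proves (3).

\medskip\noindent\emph{Step 5. Strong convergence.}
Since $J>0$, the negative part of $J_jv_j$ tends to $0$ in $L^1$. For an open set $O$ and $\delta>0$, formula \eqref{e:degree} therefore gives
\[
\limsup_j|\Phi_j^{-1}(O)|\le\delta^{-1}|O|+\limsup_j|\{J_jv_j<\delta\}| .
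\]
The last term tends to $0$ with $\delta$, because $J_j\to J>0$ in measure and $1/v_j$ is bounded in measure. So the left side is small when $|O|$ is small. By Lusin's theorem, $g\circ\Phi_j\to g$ in measure.

It follows that $A_j=(g\circ\Phi_j)G_j$ converges in measure to the tangential projection. Hence
\[
|\Phi_j^*g-g_j|_j^2=\tr(A_j^2)-2\,\tr A_j+n\to0
\]
in measure. This proves (2).
\end{proof}

\section{Compactness theorem: Scalar curvature and rigidity}

We first prove that the energies converge. This allows us to pass to the limit in \eqref{e:index}, and letting $\lambda\to\infty$ then recovers the scalar curvature of $g$. In the last subsection we prove Theorem \ref{t:torus}.

We lift $\Phi_j$ to $\hM$, using the identity on the circle factor. Note that $|d\Phi_j|_j$ has weight $n+3$. By Step 3 above, $|\Phi_j^*\beta|_j\to|\beta|_g$ in measure for every smooth differential form $\beta$.

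\subsection{Convergence of the energies}

\begin{lemma}\label{l:energy}
Let $q=2$, or let $p=\infty$ and $1<q<\infty$. The following hold on $M$ and on $\hM$.
\begin{enumerate}
\item If $u$ is smooth, then $\cE^q_{g_j}(u\circ\Phi_j)\to\cE^q_g(u)$.
\item If $u_j\to u$ in $L^1$ and $\cE^q_{g_j}(u_j)\le C$, then $u\in W^{1,1}$ and $\cE^q_g(u)\le\liminf_j\cE^q_{g_j}(u_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{e:egorov}. For (2) we may lift to the orientation cover. The functions $u_j$ are bounded in $W^{1,s}(h)$ for some $s>1$, so $u\in W^{1,s}$. When $q=2$, they converge in $L^2$ by Lemma \ref{l:sob}.

Let $\beta$ be a smooth form of degree one less than the dimension. By Step 4, $\Phi_j^*d\beta\rightharpoonup d\beta$ in $L^2$, and these forms are uniformly bounded if $p=\infty$. Hence
\[
\int du_j\wedge\Phi_j^*\beta=-\int u_j\,\Phi_j^*d\beta\longrightarrow-\int u\,d\beta=\int du\wedge\beta .
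\]
Let $q'$ be the conjugate exponent. When $q=2$, the sequence $|\Phi_j^*\beta|_j^{2}v_j$ has weight $2n(n+3)+n<p$. So Young's inequality and \eqref{e:egorov} give, in both cases,
\[
\int du\wedge\beta-\frac1{q'}\int|\beta|_g^{q'}d\mu_g\le\frac1q\liminf_j\cE^q_{g_j}(u_j).
\]
By \eqref{e:Gupper} and dominated convergence, this extends to bounded measurable $\beta$. The supremum of the left side over such $\beta$ is $\frac1q\cE_g^q(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unif}]
Theorem \ref{t:main} applies with $p=\infty$, so the $\Phi_j$ are uniformly Lipschitz. In Step 2 we may use $\Lambda$ in place of $\Lambda_j$, which gives $g\ge\Lambda^{-2}h$. For a linear function $\ell$, we have $d(\ell\circ\Phi_j)\rightharpoonup d\ell$ and
\[
|d(\ell\circ\Phi_j)|_h\le\Lambda|d(\ell\circ\Phi_j)|_j\to\Lambda|d\ell|_g .
\]
This gives $g\le\Lambda^2h$. The tensors $\Phi_j^*g-g_j$ are now bounded and tend to $0$ in measure, so they tend to $0$ in every $L^q$.

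Smooth functions are dense in $W^{1,q}$, so Lemma \ref{l:energy} proves (1). For (2), use the min--max principle and $v_j\rightharpoonup v$. Lemma \ref{l:energy}(1), applied to a finite-dimensional space of smooth functions, gives the upper bound for the limit of each eigenvalue. Rellich's theorem and Lemma \ref{l:energy}(2), applied to eigenfunctions, give the lower bound. For $q>n$, functions with $\cE^q_{g_j}\le1$ are uniformly H\"older continuous, by Morrey's inequality. Thus (1) implies that $d_{q,g_j}\to d_{q,g}$ pointwise, and equicontinuity makes the convergence uniform.
\end{proof}

\subsection{Scalar curvature of the limit}

\begin{proof}[Proof of Theorem \ref{t:main}, part (4)]
We work on $\hM$, which does not change any scalar curvature. Let $g$ be smooth near $x_0$. Let $y$ be normal coordinates of $g$ at $x_0$, defined for $|y|<2r$, where $r$ is small. Choose the connection on $\nu$ to be flat on $\{|y|<r\}$. Apply Lemma \ref{l:index} with $\Phi=\Phi_j$ and $f_j=y\circ\Phi_j$, and let $w_j$ be the norm of the resulting section.

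\medskip\noindent\emph{Step 1. Localization.}
Choose smooth functions $\chi,\chi'$ with $\chi^2+\chi'^2=1$, such that $\chi=1$ on $\{|y|\le r/4\}$ and $\chi$ is supported in $\{|y|<r/2\}$. Put
\[
z_j=(\chi\circ\Phi_j)w_j,\qquad z_j'=(\chi'\circ\Phi_j)w_j,\qquad\rho_j=|d(\chi\circ\Phi_j)|_j^2+|d(\chi'\circ\Phi_j)|_j^2 .
\]
Then $|dz_j|_j^2+|dz_j'|_j^2=|dw_j|_j^2+\rho_jw_j^2$. So \eqref{e:index} and Kato's inequality give $\mathcal Q_j(z_j)+\mathcal Q_j(z_j')\le0$, where
\[
\mathcal Q_j(z)=\int|dz|_j^2+\Big(\frac\kappa4+\lambda^2(\theta\circ\Phi_j)^2-\lambda T-F-|\cF_j^\nu|-\rho_j\Big)z^2\,d\mu_j .
\]
On the support of $z_j'$ we have $\theta\circ\Phi_j\ge r/4$. Also $\lambda T\le\lambda^2r^2/32+8T^2/r^2$. So the potential there is at least $\lambda^2r^2/32-W_j$, where $W_j$ has weight $2n+6$ and does not depend on $\lambda$. By Lemma \ref{l:sob}, $\mathcal Q_j(z_j')\ge\|z_j'\|_{2,j}^2$ for all $j$, once $\lambda\ge\lambda_0(r)$. Hence $z_j\not\equiv0$ and $\mathcal Q_j(z_j)\le0$.

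\medskip\noindent\emph{Step 2. The limit $j\to\infty$.}
Fix $\lambda\ge\lambda_0$ and normalize $\|z_j\|_{2,j}=1$. For large $j$, the potential on the support of $z_j$ equals
\[
\kappa/4+\lambda^2|f_j|^2-\lambda\|df_j\|_{\tr}-\rho_j .
\]
This expression has weight $2n+6$, and it converges in measure near the support of $\chi$. By Lemma \ref{l:sob}, the $z_j$ have bounded energy and subconverge in $L^{s_1}(h)$. By \eqref{e:egorov} and Lemma \ref{l:energy}(2), the limit $z$ lies in $H^1_0(\{|y|<r\})$ and satisfies $\int z^2d\mu_g=1$ and
\begin{equation}\label{e:limit}
\int|dz|_g^2+\Big(\frac\kappa4+\lambda^2|y|^2-\lambda\|dy\|_{\tr}-\rho\Big)z^2\,d\mu_g\le0 .
\end{equation}
Here the trace norm is taken with respect to $g$, and $\rho=|d\chi|_g^2+|d\chi'|_g^2\le C_r|y|^2$.

\medskip\noindent\emph{Step 3. The limit $\lambda\to\infty$.}
All integrals now refer to $g$, and $\Ric$ is the Ricci tensor of $g$ at $x_0$. Let $Y=y^a\partial_a$. By the Gauss lemma, $Y^\flat=y^ady^a$ and $|Y|_g=|y|$. The expansion of $g$ in normal coordinates gives
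\[
\Div\,Y=m-\tfrac13\Ric(y,y)+O(|y|^3),\qquad\|dy\|_{\tr}=\tr\sqrt{(g^{ab})}=m+\tfrac16\Ric(y,y)+O(|y|^3).
\]
Put $\eta=dz+\lambda zY^\flat$ and $\mathsf M=\lambda\int|y|^2z^2$. Then $\int|\eta|^2=\int|dz|^2+(\lambda^2|y|^2-\lambda\,\Div\,Y)z^2$. So \eqref{e:limit} implies
\begin{equation}\label{e:eta}
\int|\eta|^2+\frac\kappa4\le\frac\lambda2\int\Ric(y,y)z^2+\Big(Cr+\frac{C_r}\lambda\Big)\mathsf M ,
\end{equation}
where $C$ does not depend on $r$ or $\lambda$. In particular, $\int|\eta|^2\le C(1+\mathsf M)$ for large $\lambda$.

Let $A$ be a constant symmetric matrix, and put $Z=A_{ab}y^b\partial_a$. Then $\Div\,Z=\tr A+O(|y|^2)$. Integration by parts gives $\int z\,\eta(Z)=\lambda\int A(y,y)z^2-\frac12\int z^2\,\Div\,Z$, and hence
\[
\Big|\lambda\int A(y,y)z^2-\frac12\tr A\Big|\le C_A\Big(\sqrt{\frac{(1+\mathsf M)\mathsf M}\lambda}+\frac{\mathsf M}\lambda\Big).
\]
Taking $A$ to be the identity, we see that $\mathsf M$ is bounded, and then that $\mathsf M\to m/2$ as $\lambda\to\infty$. Taking $A=\Ric$, we see that $\lambda\int\Ric(y,y)z^2\to\frac12R_g(x_0)$. So \eqref{e:eta} gives $\kappa\le R_g(x_0)+Cr$. We finish by letting $r\to0$.
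\end{proof}

\begin{proof}[Proof of Corollary \ref{c:H}]
Let $g$ be the limit of any subsequence, as in Theorem \ref{t:unif}. Then $\cE_g^2=\cE_{\bar g}^2$. The Dirichlet energy determines its coefficients $\sqrt{\det g}\,g^{-1}$ almost everywhere, and for $n\ge3$ these determine $g$. So $g=\bar g$, and parts (3) and (4) of Theorem \ref{t:main} apply.
\end{proof}

\subsection{Stability of the torus}

\begin{proof}[Proof of Theorem \ref{t:torus}]
Here $\hM=T^m$. Twist the spinor bundle of $g_j$ by the flat unitary line bundles. The index of this family has nonzero Chern character on the dual torus \cite{Lu,GL80}. So for some flat twist there is a harmonic spinor $\Psi_j$, which we normalize by $\|\Psi_j\|_{2,j}=1$. These bundles are admissible, with $\cF_j=0$.

Let $\cP$ be the class of sequences which differ, by a term tending to $0$ in measure, from a tame sequence $\psi_j$ with $\|\nabla\psi_j\|_{2,j}\to0$. By Lemma \ref{l:sob}, the inner product of two members of $\cP$ subconverges in measure to a constant. We need two further facts.

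First, if $\|\phi_j\|_{2,j}\le C$ and $\|D\phi_j\|_{2,j}\to0$, then $\phi_j\in\cP$. Indeed, $(R_j)_-v_j$ has weight $n+2$ and tends to $0$ in measure, so it tends to $0$ in $L^{2m}$. By \eqref{e:garding} and Lemma \ref{l:sob}, $|\phi_j|$ is bounded in $L^{s_1}(h)$. The Lichnerowicz formula and Lemma \ref{l:sob}(2) then give $\|\nabla\phi_j\|_{2,j}\to0$. So $|\phi_j|$ differs from its bounded mean value by $o(1)$ in $L^{s_1}$, and we may truncate $\phi_j$ at a fixed height. In particular $\Psi_j\in\cP$, and $|\Psi_j|$ subconverges to a positive constant.

Second, if $\alpha_j$ is harmonic with $\|\alpha_j\|_{2,j}\le C$, then Clifford multiplication by $\alpha_j$ preserves $\cP$. To see this, let $\psi_j$ be tame with $\|\nabla\psi_j\|_{2,j}\to0$, and put $\phi_j=\alpha_j\cdot\psi_j$. By \eqref{e:clifford}, $\|D\phi_j\|_{1,j}\to0$. Choose $t_j\to\infty$ with $t_j\|D\phi_j\|_{1,j}\to0$. By \eqref{e:L1}, $\phi_j-\phi_j^{t_j}\to0$ in measure. By \eqref{e:spectral} and the first fact, $\phi_j^{t_j}\in\cP$.

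Now let $\alpha_j^a=dx^a+d\zeta_j^a$ be the $g_j$-harmonic form on $T^n$ in the class of $dx^a$, with $\int\zeta_j^a\,d\mu_h=0$. Then $\|\alpha_j^a\|_{2,j}\le\|dx^a\|_{2,j}\le C$. Apply \eqref{e:gram} to $\Psi_j$ and use the two facts. Along a subsequence, the Gram matrix of the $\alpha_j^a$ converges in measure to a constant matrix $G$. Their Jacobian converges in measure to a constant $J$, and $J^2=\det G$.

It follows that $|d\zeta_j|_h\le C\Lambda_j$ outside sets of measure tending to $0$. Lemma \ref{l:trunc} gives smooth maps $\tilde\zeta_j:T^n\to\RR^n$, bounded in $W^{1,p}$, with $|d\tilde\zeta_j-d\zeta_j|_j\to0$ in measure. Put $\Phi_j(x)=x+\tilde\zeta_j(x)$. The forms $\Phi_j^*dx^a$ have the same limits $G$ and $J$. By \eqref{e:egorov},
\[
1=\int_{T^n}\Phi_j^*(dx^1\wedge\dots\wedge dx^n)\longrightarrow J\lim_j\Vol(T^n,g_j).
\]
So $J>0$ and $G$ is invertible. The flat metric $g_0=(G^{-1})_{ab}\,dx^adx^b$ has volume $1/J=\lim_j\Vol(T^n,g_j)$. As in Step 5 of Section 3, $|\Phi_j^*g_0-g_j|_j\to0$ in measure. Finally, $|\Phi_j^*g_0-g_j|_h$ has weight $2$, so it tends to $0$ in $L^q$ for $q<p/2$.
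\end{proof}

\appendix

\section{Lipschitz truncation}

The next lemma is a form of the truncation method of Acerbi--Fusco \cite{AF} and Zhang \cite{Zh}. All norms in it refer to $h$.

\begin{lemma}\label{l:trunc}
Let $U_j:M\to\RR^N$ be smooth maps, bounded in $W^{1,s}$ for some $s>1$. Let $b_j\ge0$ be bounded in $L^q$, where $n<q\le\infty$, and suppose that $|\{|dU_j|>b_j\}|\to0$. Then there are smooth maps $V_j$, bounded in $W^{1,q}$, such that $|V_j-U_j|+|dV_j-dU_j|\to0$ in measure.
\end{lemma}

\begin{proof}
By H\"older's inequality, $f_j=(|dU_j|-b_j)_+$ tends to $0$ in $L^1$. If $q<\infty$, choose $L_j\to\infty$ with $L_j^{q-1}\|f_j\|_1\to0$. If $q=\infty$, let $L_j=1+\sup_i\|b_i\|_\infty$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put
\[
Z_j=\{\mathcal Mb_j>L_j\}\cup\{\mathcal Mf_j>L_j\}.
\]
The maximal inequalities give $|Z_j|\to0$, and $L_j^q|Z_j|\le C$ if $q<\infty$.

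We have $|U_j(x)-U_j(x')|\le C\,d_h(x,x')\big(\mathcal M|dU_j|(x)+\mathcal M|dU_j|(x')\big)$. So $U_j$ is $CL_j$-Lipschitz on $M\setminus Z_j$. Let $V_j$ be a $CL_j$-Lipschitz extension of this restriction. Almost everywhere on $M\setminus Z_j$ we have $dV_j=dU_j$ and $f_j\le L_j$. For $q<\infty$ it follows that
\[
\|dV_j\|_q^q\le C\big(\|b_j\|_q^q+L_j^{q-1}\|f_j\|_1+L_j^q|Z_j|\big)\le C .
\]
For $q=\infty$ the bound is immediate. Since $V_j=U_j$ outside $Z_j$, the maps $V_j$ are bounded in $W^{1,q}$. Mollifying each $V_j$ at a sufficiently small scale makes it smooth.
\end{proof}

\section{Resolvent estimates}

\begin{lemma}\label{l:resolvent}
For an admissible sequence of Dirac bundles, every Lipschitz section $\phi$ and every $t>0$ satisfy
\[
\|\phi-(1+itD)^{-1}\phi\|_{1,j}\le C\big(t^{1/(4m)}+t\big)\|D\phi\|_{1,j}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth section with $|\zeta|\le1$. Put $P=D+i/t$ and $\xi=P^{-1}\zeta$. Then
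\[
\int\langle\phi-(1+itD)^{-1}\phi,\zeta\rangle\,d\mu_j=\int\langle D\phi,\xi\rangle\,d\mu_j .
\]
So it suffices to show that $w=|\xi|$ satisfies $\bar w:=\max w\le C(t^{1/(4m)}+t)$. We use De Giorgi's method. The spectral theorem and Lemma \ref{l:sob}(1) give $\|w\|_1\le C\|\xi\|_{2,j}\le Ct$.

For $k>0$ let $A_k=\{w>k\}$ and $\beta=(1-k/w)_+$. We compute ${\rm Re}\int\langle P\xi,P(\beta\xi)\rangle\,d\mu_j$ in two ways. Since $P(\beta\xi)=\beta\zeta+d\beta\cdot\xi$ and $w|d\beta|_j\le|dw|_j$, it is at most $\int_{A_k}(1+|dw|_j)\,d\mu_j$. Since $P^*P=D^2+t^{-2}$, the Lichnerowicz formula shows that it is at least
\[
\int_{A_k}\beta|\nabla\xi|^2+\frac kw|dw|_j^2-C\Lambda_j^2w^2\,d\mu_j\ \ge\ \int_{A_k}|dw|_j^2-C\Lambda_j^2w^2\,d\mu_j .
\]
The last step uses Kato's inequality and $\beta+k/w=1$ on $A_k$. As $\Lambda_j^2v_j$ is bounded in $L^{2m}$, we obtain
\[
\int_{A_k}|dw|_j^2d\mu_j\le C(1+\bar w)^2\int_{A_k}\Lambda_j^2\,d\mu_j\le C(1+\bar w)^2|A_k|^{2/s_1}.
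\]

We have $|A_k|\le Ct/k$. If $t/k$ is small, then $(w-k)_+$ vanishes on half of $\hM$. The Sobolev--Poincar\'e inequality of $h$ and Lemma \ref{l:sob}(1) then give, for $l>k$,
\[
(l-k)|A_l|^{1/s_2}\le C(1+\bar w)|A_k|^{1/s_1}.
\]
Since $1/s_1-1/s_2=1/(2m)$, Stampacchia's iteration lemma \cite[Chapter II, Lemma B.1]{KS} yields
\[
\bar w\le k+C(1+\bar w)(t/k)^{1/(2m)} .
\]
Hence there is $c>0$ such that $\bar w\le2k+C(t/k)^{1/(2m)}$ whenever $t/k\le c$. Take $k=\sqrt t$ if $t\le c^2$, and $k=t/c$ otherwise.
\end{proof}

\end{document}
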